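\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\monster}{\mathcal U}
\DeclareMathOperator{\tp}{tp}

\title[Invariant NIP types]{Invariant NIP types are definable over finitely satisfiable types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Simon proved that an invariant type of dp-rank 1 is finitely satisfiable or definable. We obtain the corresponding structure theorem in all ranks: in any theory, an NIP type which is invariant over a model $M$ is definable over a type finitely satisfiable in $M$. In particular, each of its $\phi$-definitions depends on only finitely many formulas, as Simon conjectured.

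We then construct a dp-minimal theory with a formula which does not fork over $M$ and belongs to no $M$-definable type. This refutes the conjecture that definable types are dense among non-forking types in dp-minimal theories.
\end{abstract}
\maketitle

Let $M$ be a model and $p(x)$ a global $M$-invariant type. Such a type is described by the sets $d_p\phi=\{b:\phi(x;b)\in p\}$, and there are two classical ways to produce these sets from $M$. If $p$ is definable, then $d_p\phi$ is an $M$-definable set. If $p$ is finitely satisfiable, then $d_p\phi$ is a pointwise limit of the sets defined by $\phi(m;y)$, $m\in M$. Simon \cite[Theorem 2.8]{SimDp} showed that, in any theory, every invariant type of dp-rank 1 is of one of these two kinds.

In rank 2 the two behaviours can mix: in a dense linear order, take the product of the heir and the coheir of the type at $+\infty$. Simon proposed in \cite{SimDp}, and again in \cite[Section 5]{SimInv}, that an invariant type in an NIP theory should always be analysable into a finitely satisfiable part and a definable quotient. Our main theorem gives such an analysis. As in the rank 1 case, the hypothesis is on the type alone. It holds for all types of finite dp-rank and for all types in NIP theories.

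\begin{thm}[$T$ any theory]\label{th_main}
Let $p(x)$ be a global $M$-invariant NIP type. Then there is a global type $q(z)$ in at most $|T|$ variables, finitely satisfiable in $M$, such that for every $\phi(x;y)\in L$ there is $\theta(z;y)\in L$ with
\[\phi(x;b)\in p\iff \theta(z;b)\in q\qquad\text{for all }b\in\monster.\]
\end{thm}

Thus $p$ becomes definable once a realisation of $q$ is allowed as a parameter. The dichotomy in rank 1 corresponds to the two extreme cases, where $q=p$ and where $q$ is realised in $M$. The following consequence proves \cite[Conjecture 5.4]{SimInv}.

\begin{cor}\label{cor_finite}
Let $p(x)$ be a global $M$-invariant NIP type and $\Delta$ a finite set of formulas. There is a finite set $\Delta'$ such that, for $\phi(x;y)\in\Delta$, whether $\phi(x;b)\in p$ depends only on $\tp_{\Delta'}(b/M)$.
\end{cor}

The hypothesis cannot be localised further. Both statements fail if we only assume that the formula $\phi$ is NIP (Proposition \ref{prop_local}).

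The closest earlier result beyond rank 1 is due to Laskowski \cite{Las}. He shows that in a monadically NIP theory (a special kind of dp-minimal theory) the variables of an invariant type split into a finitely satisfiable part and a definable part. Such a splitting already fails in real closed fields. There, if $(a_1,a_2)$ realises the product above, then $a_1$ and $a_1+a_2$ have definable types, but the pair they form does not. For general NIP theories, Hrushovski and Pillay \cite{HP} proved that $d_p\phi$ is a finite Boolean combination of sets type-definable over $M$. This gives no control on the formulas needed to define those sets.

The second part of the paper is about the existence of definable types. Suppose that $\phi(x;b)$ does not fork over $M$. The definable $(p,q)$-theorem says that $\{\phi(x;b'):b'\models\delta\}$ is consistent for some $\delta\in\tp(b/M)$. It was proved in \cite{SimDp} for dp-minimal theories of small or medium directionality, by Boxall and Kestner \cite{BK} for distal theories, and by Kaplan \cite{Kap} for NIP theories. The case of NIP formulas is the subject of the recent preprint \cite{BKR}. For dp-minimal theories, Simon \cite[Conjecture 5.2]{SimInv} conjectured the stronger statement that $\phi(x;b)$ belongs to an $M$-definable type. Simon and Starchenko \cite{SS} proved this when every non-empty unary definable set contains a type definable over the same parameters, and Laskowski \cite{Las} proved it for monadically NIP theories. We show that it is false in general.

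\begin{thm}\label{th_counter}
There are a dp-minimal theory $T$ in a finite relational language and a formula $\phi(x_1,x_2;y)$, $|x_1|=|x_2|=1$, with the following property. For every $M\models T$ there is $d$ such that $\phi(x_1,x_2;d)$ does not fork over $M$ and belongs to no global $M$-definable type.
\end{thm}

By the rank 1 dichotomy, two variables are needed for this. The example also marks a limit of Theorem \ref{th_main}: the definable quotient cannot be required to extend to a global definable type (Remark \ref{rem_quotient}).

The proof of Theorem \ref{th_main} uses one device twice. We pass to a condition which minimises a VC-dimension and take a shattered tuple of maximal length as a parameter. When one more point is added some pattern must be missing, and the missing pattern tells us on which side the point lies. The first application produces an externally definable family of approximations to $d_p\phi$. The second removes the external parameter.

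\section{Setting and basic facts}

We work in a monster model $\monster$ of a complete $L$-theory $T$, and $M$ is always a small model. No assumption is made on $T$ unless it is stated. We refer to \cite{Guide} for invariant types, their products and Morley sequences, and dp-rank.

Write $\phi^1$ for $\phi$ and $\phi^0$ for $\neg\phi$. For $\bar b=(b_i:i<n)$ and $\epsilon\in 2^n$, put
\[\phi^\epsilon(x;\bar b)=\bigwedge_{i<n}\phi^{\epsilon(i)}(x;b_i).\]
A formula $\rho(x)\in L(\monster)$ \emph{$\phi$-shatters} $\bar b$ if $\rho(x)\wedge\phi^\epsilon(x;\bar b)$ is consistent for every $\epsilon\in 2^n$.

If $T$ is NIP, then forking and dividing over $M$ coincide, and a global type does not fork over $M$ if and only if it is $M$-invariant (\cite{CK}, \cite[Chapter 5]{Guide}). In arbitrary theories we use a theorem of Kruckman and Ramsey. A formula $\zeta(y;b)$ \emph{Kim-divides} over $M$ if $\{\zeta(y;b_t):t<\omega\}$ is inconsistent for some Morley sequence $(b_t)$ over $M$ of a global $M$-invariant extension of $\tp(b/M)$. A type \emph{Kim-forks} if it implies a finite disjunction of such formulas.

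\begin{fact}[{\cite[Theorem 2.26]{KR}}]\label{fact_strict}
Every type over $M$ has a global $M$-invariant extension $r$ which is \emph{Kim-strict}: if $C\supseteq M$ is small and $h\models r|_C$, then $\tp(C/Mh)$ does not Kim-fork over $M$.
\end{fact}

The condition on $r$ says that it omits certain formulas, so by compactness the fact also holds for types in infinitely many variables. We use it as follows. With $h$ and $C$ as above, let $b_0$ be a finite subtuple of $h$, and let $(b_t:t<\omega)$ be a Morley sequence over $M$ of an $M$-invariant type. Then:
\begin{itemize}
\item[$(\dagger)$] the sequence $(b_t)$ has a conjugate over $Mb_0$ all of whose terms have the same type over $C$.
\end{itemize}
Indeed, as no formula of $\tp(C/Mb_0)$ Kim-divides, there is $C'$ with $C'b_t\equiv_M Cb_0$ for all $t$. Now move $C'$ to $C$ over $Mb_0$.

\subsection{NIP types}

\begin{defi}
The formula $\phi(x;y)$ is \emph{NIP on} $\rho(x)$ if there is a bound on the lengths of the tuples $\phi$-shattered by $\rho$. A complete type $\pi(x)$, over a small set or over $\monster$, is \emph{NIP} if every $\phi(x;y)\in L$ is NIP on some formula of $\pi$.
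\end{defi}

The same then holds for formulas $\phi$ with parameters. A type is NIP if and only if its dp-rank is bounded by some cardinal (see \cite[Chapter 4]{Guide} and \cite{EK}). If a global type $p$ is NIP, then so is $p|_A$ for some small $A$. Even when $p$ is $M$-invariant, $p|_M$ need not be NIP \cite{EK}, and we do not assume that it is.

Suppose that $\phi$ is NIP on $\rho$ and that both are over $A$. Then $\rho(x)\wedge\phi(x;y)$ is an NIP formula over $A$, which has two consequences. If $a\models\rho$ and $(b_t:t<\omega)$ is $A$-indiscernible, the truth value of $\phi(a;b_t)$ is eventually constant. Dually, if $(a_t:t<\omega)$ is an $A$-indiscernible sequence of realisations of $\rho$, the truth value of $\phi(a_t;b)$ is eventually constant for every $b$.

The next two lemmas are versions for NIP types of familiar facts. The first is shrinking of indiscernibles. The second is the honest definitions argument of Chernikov and Simon \cite{CS}.

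\begin{lemma}\label{lem_shrink}
Let $\pi\in S(A)$ be NIP, $\kappa=(|T|+|A|)^+$, and $(w_i:i<\kappa)$ an $A$-indiscernible sequence of finite tuples. If $\bar c$ is a finite tuple of realisations of $\pi$, then some end segment of the sequence is indiscernible over $A\bar c$.
\end{lemma}
\begin{proof}
Every complete extension of $\pi$ is NIP. So by induction it is enough to treat a single realisation $c$. Suppose that no end segment is indiscernible over $Ac$. As $\kappa$ is regular and larger than $|L(A)|$, there is one formula $\delta(x;\bar w)\in L(A)$ such that $\delta(c;\bar w)$ takes both truth values on the increasing tuples of every end segment. Choose increasing tuples $\bar w_0,\bar w_1,\ldots$, each lying after the previous one, such that $\delta(c;\bar w_t)$ holds exactly for even $t$. They form an $A$-indiscernible sequence, a contradiction.
\end{proof}

\begin{lemma}\label{lem_honest}
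Let $\pi\in S(A)$ be NIP, and let $B$ be a small set of realisations of $\pi$, all satisfying $\chi(x;e)$. Then there are a finite tuple $\bar c$ of realisations of $\pi$ and $\zeta(x)\in L(A\bar c)$ such that $B\subseteq\zeta(\monster)\subseteq\chi(\monster;e)$.
\end{lemma}
\begin{proof}
Let $q(x)$ be a global type finitely satisfiable in $B$. It contains $\pi$ and $\chi(x;e)$. Try to choose $c_t\models q|_{ABc_{<t}}$, for $t<\omega$, so that $\chi(c_t;e)$ holds exactly for even $t$. This would give an $A$-indiscernible sequence of realisations of $\pi$ with infinite alternation, so the construction stops. It can only stop at an odd stage $t$, and then some $\zeta_q(x)\in q|_{ABc_{<t}}$ implies $\chi(x;e)$.

The space of global types finitely satisfiable in $B$ is compact, so finitely many of the formulas $\zeta_q$ cover it. Let $\zeta$ be their disjunction.
\end{proof}

\section{Invariant types}

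\subsection{Separating definable sets}

Suppose that $E\subseteq M^n$ is externally definable by an NIP formula. We will see that the instances of one formula suffice to separate any definable subset of $E$ from any definable subset of its complement. We need this in a more general form, in which a formula and its negation are replaced by two formulas.

Fix $\alpha_0(u;w),\alpha_1(u;w)\in L(\monster)$. A set $S\subseteq\monster^{|w|}\times\{0,1\}$ is \emph{realisable} if there is $e$ such that $\alpha_l(e;w)$ holds for all $(w,l)\in S$. For $\bar w=(w_i:i<n)$ and $\epsilon\in 2^n$, let $[\bar w,\epsilon]=\{(w_i,\epsilon(i)):i<n\}$. The pair $(\alpha_0,\alpha_1)$ \emph{shatters} $\bar w$ if every $[\bar w,\epsilon]$ is realisable. It has \emph{finite VC-dimension} if the tuples it shatters have bounded length. (Such a pair is a partial concept class in the sense of \cite{AHHM}.) We identify a pair $D=(D_0,D_1)$ of subsets of $\monster^{|w|}$ with the set $(D_0\times\{0\})\cup(D_1\times\{1\})$.

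\begin{prop}\label{prop_sep}
Assume that $(\alpha_0,\alpha_1)$ has finite VC-dimension. Let $\mathcal D$ be a non-empty family of pairs of definable sets, closed under finite unions, such that every finite subset of every $D\in\mathcal D$ is realisable. Then there is $\theta(t;w)\in L$ such that for every $D\in\mathcal D$, some instance $\theta(c;w)$ is true on $D_1$ and false on $D_0$.
\end{prop}
\begin{proof}
Say that $D\in\mathcal D$ \emph{$k$-shatters} $\bar w$ if $S\cup[\bar w,\epsilon]$ is realisable for every $\epsilon$ and every $S\subseteq D$ of size at most $k$. This property passes to subtuples, and the empty tuple always has it. Let $v(D,k)$ be the maximal length of a tuple $k$-shattered by $D$, which is finite by assumption. Choose $D^*\in\mathcal D$ and $k<\omega$ for which $n=v(D^*,k)$ is as small as possible.

For $\bar w$ of length $n$, let $\theta(\bar w;w)$ say:
\begin{quote}
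there are $\epsilon\in 2^n$ and $S\subseteq D^*$ of size at most $k$ such that $S\cup[\bar w,\epsilon]\cup\{(w,0)\}$ is not realisable.
\end{quote}
This is first order. Its parameters are those of $\alpha_0$, $\alpha_1$ and $D^*$, and we absorb them in $t$ together with $\bar w$.

Let $D\in\mathcal D$. We may assume that $D\supseteq D^*$. By minimality $v(D,k+1)\geq n$, so some $\bar w$ of length $n$ is $(k+1)$-shattered by $D$. Therefore, if $w\in D_l$, then
\[S\cup[\bar w,\epsilon]\cup\{(w,l)\}\]
is realisable for all $\epsilon\in2^n$ and all $S\subseteq D^*$ of size at most $k$. For $l=0$, this says that $\theta(\bar w;w)$ fails. For $l=1$, it shows that if $\theta(\bar w;w)$ failed, then $D^*$ would $k$-shatter the tuple $(\bar w,w)$ of length $n+1$. Hence $\theta(\bar w;w)$ is false on $D_0$ and true on $D_1$.
\end{proof}

This argument is modelled on Shelah's proof of definability of types by minimising a local rank. Reading off a value from a missing pattern is also familiar from the compression schemes of Floyd and Warmuth \cite{FW} for maximum classes.

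The next lemma provides the pair to which we will apply the proposition. If $T$ is NIP it is trivial, with $\sigma$ the formula $x=x$.

\begin{lemma}\label{lem_pair}
Let $p(x)$ be a global NIP type. Let $\chi(x;u)$ and $\xi_j(x;w)$, $j\in J$, be finitely many formulas over $M$. Then there is $\sigma(x)\in p$ such that the following pair has finite VC-dimension:
\begin{align*}
\alpha_0(u;w)&=\bigwedge_{j\in J}\exists x\,\bigl(\sigma(x)\wedge\chi(x;u)\wedge\xi_j(x;w)\bigr),\\
\alpha_1(u;w)&=\bigvee_{j\in J}\neg\exists x\,\bigl(\chi(x;u)\wedge\xi_j(x;w)\bigr).
\end{align*}
\end{lemma}
\begin{proof}
Take a small $A\supseteq M$ such that $\pi=p|_A$ is NIP, and let $\kappa=(|T|+|A|)^+$. Write $\alpha_0^\sigma$ to display the dependence on $\sigma$, and suppose that no $\sigma\in\pi$ works. By Ramsey's theorem and compactness, for each $\sigma\in\pi$ there is an $A$-indiscernible sequence all of whose finite increasing subtuples are shattered by $(\alpha_0^\sigma,\alpha_1)$. Strengthening $\sigma$ strengthens $\alpha_0^\sigma$. So by compactness again, there are an $A$-indiscernible sequence $(w_i:i<\kappa)$ and a tuple $e$ such that:
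\begin{itemize}
\item $\alpha_0^\sigma(e;w_i)$ holds for all even $i$ and all $\sigma\in\pi$;
\item $\alpha_1(e;w_i)$ holds for all odd $i$.
\end{itemize}

For even $i$ and $j\in J$, choose $a_{i,j}\models\pi$ satisfying $\chi(x;e)\wedge\xi_j(x;w_i)$. Lemma \ref{lem_honest} gives a finite tuple $\bar c$ of realisations of $\pi$ and $\zeta(x)\in L(A\bar c)$ which holds of every $a_{i,j}$ and implies $\chi(x;e)$. Then $\bigwedge_{j}\exists x\,(\zeta(x)\wedge\xi_j(x;w_i))$ holds if and only if $i$ is even. This contradicts Lemma \ref{lem_shrink}.
\end{proof}

\subsection{Conjugates of a formula}

An invariant type contains, with any formula, all its conjugates over $M$. We show that consistency of an $L(M)$-formula with all these conjugates can be ensured by a single formula of the type. For NIP theories this follows from the theorem of Chernikov and Kaplan \cite{CK} that strict Morley sequences witness forking. The proof below adapts their array construction.

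\begin{prop}\label{prop_conj}
Let $p(x)$ be a global $M$-invariant NIP type. Let $\psi(x;y)\in L(M)$ and suppose that $\psi(x;g)\in p$. Then there is $\rho(x)\in p$ such that for every $\gamma(x)\in L(M)$ consistent with $\rho(x)$, the set
\[\{\gamma(x)\}\cup\{\psi(x;g'):g'\equiv_M g\}\]
is consistent.
\end{prop}
\begin{proof}
Take $\rho_0(x;f)\in p$, with all parameters displayed, and $n<\omega$ such that $\rho_0(x;f)$ does not $\psi$-shatter any tuple of length $n$. Let $h$ enumerate an $|M|^+$-saturated small model containing $Mg$. Let $r$ be a Kim-strict extension of $\tp(h/M)$, and let $s$ be a global coheir of $\tp(f/M)$. Choose $h_0,\ldots,h_{n-1}$ with $h_i\models r|_{Mh_{<i}}$. After moving them by an automorphism over $M$, we may assume that $f\models s|_{Mh_{<n}}$. Let $g_i$ be the subtuple of $h_i$ corresponding to $g$, and put
\[\rho(x)=\rho_0(x;f)\wedge\bigwedge_{i<n}\psi(x;g_i).\]
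By invariance, $\rho\in p$.

\smallskip\noindent
\underline{Claim}: If $a\models\rho$, then there is $i<n$ such that $\psi(a;g')$ holds for every $g'$ in $h_i$ with $g'\equiv_M g$.

\smallskip
The proposition follows by taking $a\models\rho\wedge\gamma$, since every finite tuple of realisations of $\tp(g/M)$ is conjugate over $M$ to one in $h_i$.

Suppose that the claim fails for $a$. Let $q$ be a global coheir of $\tp(g/M)$. For each $i<n$, take $g_i'\equiv_M g$ in $h_i$ with $\neg\psi(a;g'_i)$, and then $g_i''\models q|_{Mg_ig_i'}$ in $h_i$. The formula $\psi(a;y)$ takes different values on the two entries of one of the pairs $(g_i,g_i'')$, $(g_i',g_i'')$. Call that pair $(b_{i,0},b_{i,1})$.

By induction on $i<n$, we extend this pair to a Morley sequence $J_i=(b_{i,t}:t<\omega)$ of $q$ over $M$. Writing $C_i=Mh_{<i}J_{<i}$, we require:
\begin{itemize}
\item[$(1)_i$] all the pairs $(b_{i,2t},b_{i,2t+1})$, $t<\omega$, have the same type over $C_i$;
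\item[$(2)_i$] $h_j\models r|_{C_ih_{<j}}$ for $i\leq j<n$, and $f\models s|_{C_ih_{<n}}$.
\end{itemize}
We have $(2)_0$. Assume $(2)_i$, so that $h_i\models r|_{C_i}$. A Morley sequence of $q$, grouped in pairs, is a Morley sequence of $q^{(2)}$. Hence $(\dagger)$ gives $J_i$ satisfying $(1)_i$. By $(2)_i$, the tuple $(h_{i+1},\ldots,h_{n-1},f)$ realises over $C_ih_i$ the appropriate product of $s$ and copies of $r$. Moving $J_i$ by an automorphism over $C_ih_i$, we may assume that this tuple realises that product over $C_ih_iJ_i$. This preserves $(1)_i$ and the first two terms of $J_i$, and it gives $(2)_{i+1}$.

At the end we have $f\models s|_{C_n}$, so each $J_i$ is indiscernible over $Mf$. As $a\models\rho_0(x;f)$, the truth value of $\psi(a;b_{i,t})$ is eventually constant. It differs at $t=0$ and $t=1$, so there are $l<2$ and $t<\omega$, depending on $i$, such that $\psi(a;y)$ takes different values on
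\[d_i^0=b_{i,l}\qquad\text{and}\qquad d_i^1=b_{i,2t+l}.\]
Let $r_i$ be the restriction of $r$ to the variables corresponding to the subtuple $d_i^0$ of $h_i$. By $(1)_i$ and $(2)_i$, both $d_i^0$ and $d_i^1$ realise $r_i|_{C_i}$. Moreover $C_i$ contains $d_j^0$ and $d_j^1$ for $j<i$. Therefore the tuples
\[\bigl(f,d_{n-1}^{\epsilon(n-1)},\ldots,d_0^{\epsilon(0)}\bigr),\qquad\epsilon\in2^n,\]
all realise $(s\otimes r_{n-1}\otimes\cdots\otimes r_0)|_M$. As $\epsilon$ varies, the truth values of the formulas $\psi(a;d_i^{\epsilon(i)})$, $i<n$, run through all $2^n$ patterns. Hence $\rho_0(x;f)$ $\psi$-shatters $(d_i^0:i<n)$, contrary to the choice of $n$.
\end{proof}

\subsection{The finitely satisfiable part}

We first prove a finite form of Theorem \ref{th_main}. The point is that the tuples $b_j$ are arbitrary, while $m$ lies in $M$ and $\theta$ does not depend on $n$.

\begin{thm}\label{th_finite}
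Let $p(x)$ be a global $M$-invariant NIP type and $\phi(x;y)\in L$. There is $\theta(z;y)\in L$ such that for all $n<\omega$ and $b_0,\ldots,b_{n-1}\in\monster$, there is $m\in M$ with
\[\models\theta(m;b_j)\iff\phi(x;b_j)\in p\qquad\text{for all }j<n.\]
\end{thm}
\begin{proof}
For each formula of $p$, consider the supremum of the lengths of the tuples \emph{from $M$} that it $\phi$-shatters. Since $p$ is NIP, this is finite for some formula. Let $d$ be the least value, and let it be attained by $\chi(x;e)\in p$, where $\chi(x;u)\in L$. Thus:
\begin{itemize}
\item[$\bullet_0$] $\chi(x;e)$ $\phi$-shatters no tuple of length $d+1$ from $M$;
\item[$\bullet_1$] every formula of $p$ $\phi$-shatters some tuple of length $d$ from $M$.
\end{itemize}
Let $w=(\bar y,y)$, where $\bar y$ consists of $d$ copies of $y$. For $\epsilon\in2^d$, put
\[\xi_\epsilon(x;w)=\phi^\epsilon(x;\bar y)\wedge\neg\phi(x;y).\]
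Apply Lemma \ref{lem_pair} to $\chi$ and the $\xi_\epsilon$. It gives $\sigma(x;f)\in p$, with its parameters now displayed, and a pair $(\alpha_0,\alpha_1)$ of finite VC-dimension. Note that $\alpha_1$ has no parameters.

Let $\mathcal D$ be the family of all pairs $(D_0,D_1)$ of $M$-definable subsets of $\monster^{|w|}$ such that:
\begin{itemize}
\item $\alpha_0(e';w)$ holds for all $w\in D_0$ and all $e'\equiv_M e$;
\item $\alpha_1(e;w)$ holds for all $w\in D_1\cap M^{|w|}$.
\end{itemize}
This family contains $(\emptyset,\emptyset)$ and is closed under finite unions.

\smallskip\noindent
\underline{Claim 1}: Every finite subset of every $D\in\mathcal D$ is realisable.

Proof: Let $k<\omega$ and $\delta(u)\in\tp(e/M)$. Consider the $L(M)$-sentence
\[(\forall w_0,\ldots,w_{k-1}\in D_1)\,\exists u\,\Bigl(\delta(u)\wedge\bigwedge_{i<k}\alpha_1(u;w_i)\Bigr).\]
When the $w_i$ are in $M$, the tuple $e$ is a witness for $u$. As $M\prec\monster$, the sentence holds in $M$, hence also in $\monster$. By compactness, for every finite $W\subseteq D_1$ there is $e'\equiv_M e$ such that $\alpha_1(e';w)$ holds on $W$. For this $e'$, the formula $\alpha_0(e';w)$ holds on all of $D_0$. This proves the claim.

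\smallskip
Let $\theta(t;\bar y,y)$ be given by Proposition \ref{prop_sep}. We show that it has the required property, with $z=(t,\bar y)$. Fix $b_0,\ldots,b_{n-1}$ and let $\eta\in2^n$ be such that $\phi^\eta(x;\bar b)\in p$.

\smallskip\noindent
\underline{Claim 2}: There are $\bar m\in M$ and $D\in\mathcal D$ such that $(\bar m,b_j)\in D_{\eta(j)}$ for all $j<n$.

Proof: Apply Proposition \ref{prop_conj} to the formula $\chi(x;e)\wedge\sigma(x;f)\wedge\phi^\eta(x;\bar b)$ of $p$, with $g=(e,f,\bar b)$, to obtain $\rho\in p$. By $\bullet_1$, $\rho$ $\phi$-shatters some $\bar m$ of length $d$ from $M$. So each $\phi^\epsilon(x;\bar m)$ is consistent with the set of all $M$-conjugates of that formula. Using three of these conjugates, we see that
\begin{equation}\tag{$*$}
\models\exists x\,\bigl(\sigma(x;f)\wedge\chi(x;e')\wedge\phi^\epsilon(x;\bar m)\wedge\phi^{\eta(j)}(x;b')\bigr)
\end{equation}
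whenever $j<n$, $\epsilon\in2^d$, $e'\equiv_Me$ and $b'\equiv_Mb_j$. By compactness, there are formulas $\delta_j(y)\in\tp(b_j/M)$ such that $(*)$ holds whenever $j<n$, $\epsilon\in2^d$, $e'\equiv_Me$ and $b'\models\delta_j$. For $l=0,1$, put
\[D_l=\{\bar m\}\times\bigcup_{\eta(j)=l}\delta_j(\monster).\]

If $\eta(j)=0$ and $b'\models\delta_j$, then $(*)$ says that $\alpha_0(e';\bar m,b')$ holds for all $e'\equiv_Me$. Now suppose that $\eta(j)=1$ and $b'\in\delta_j(M)$. By $\bullet_0$, some $\phi$-pattern on $(\bar m,b')$ is inconsistent with $\chi(x;e)$. By $(*)$ with $e'=e$, that pattern is negative at $b'$. So it is one of the formulas $\xi_\epsilon(x;\bar m,b')$, and $\alpha_1(e;\bar m,b')$ holds. Hence $D\in\mathcal D$, which proves the claim.

\smallskip
By the choice of $\theta$, there is $c$ such that $\theta(c;w)$ is true on $D_1$ and false on $D_0$. Both sets are $M$-definable, so we may take $c\in M$. Then $\theta(c;\bar m,b_j)$ holds if and only if $\eta(j)=1$, and $m=(c,\bar m)$ is as required.
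\end{proof}

\begin{proof}[Proof of Theorem \ref{th_main} and Corollary \ref{cor_finite}]
For each $\phi(x;y)\in L$, let $\theta_\phi(z_\phi;y)$ be given by Theorem \ref{th_finite}. Take the tuples $z_\phi$ to be pairwise disjoint and let $z$ be their concatenation. As $\phi$ and $b\in\monster$ vary, the sets
\[\bigl\{m\in M^{|z|}:\ \models\theta_\phi(m_\phi;b)\iff\phi(x;b)\in p\bigr\}\]
have the finite intersection property. Extend them to an ultrafilter on $M^{|z|}$, and let $q$ be the limit of $\tp(m/\monster)$ along it. This proves the theorem.

For the corollary, take $\Delta'=\{\theta_\phi:\phi\in\Delta\}$. If $b$ and $b'$ satisfy the same formulas $\theta_\phi(m;y)$, $m\in M$, then Theorem \ref{th_finite} applied to $b,b'$ shows that $\phi(x;b)\in p$ if and only if $\phi(x;b')\in p$.
\end{proof}

One can arrange for the finitely satisfiable tuple to define not only $p$, but also its own relation to a realisation of $p$. In the next statement, $a$ and $c$ lie in an elementary extension of $\monster$.

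\begin{cor}\label{cor_quotient}
Assume that $\tp(a/\monster)$ is $M$-invariant and NIP. Then there is a tuple $c$ of size at most $|T|$ such that:
\begin{itemize}
\item[$\bullet_0$] $\tp(c/\monster)$ is finitely satisfiable in $M$, and $\tp(a,c/\monster)$ is $M$-invariant;
\item[$\bullet_1$] for every $\phi\in L$ there is $\theta\in L$ such that $\phi(a,c;b)\leftrightarrow\theta(c;b)$ holds for all $b\in\monster$.
\end{itemize}
\end{cor}
\begin{proof}
Let $q$ be given by Theorem \ref{th_main}, and let $c=(c_i:i<\omega)$ be a Morley sequence of $q$ over $\monster a$. Then $\bullet_0$ holds. Suppose that $\phi$ mentions only $c_0,\ldots,c_{n-1}$. Treating the corresponding variables as parameter variables, we find $\theta\in L$ such that
\[\models\phi(a,\bar m;b)\leftrightarrow\theta(c_0,\bar m;b)\qquad\text{for all }\bar m\in M,\ b\in\monster.\]
The invariant extension of $q^{(n)}$ to the larger model is the limit of an ultrafilter on tuples $\bar m$ from $M$. It is realised by $(c_0,\ldots,c_{n-1})$ over $\monster a$, and by $(c_1,\ldots,c_n)$ over $\monster c_0$. Taking the limit on each side gives $\phi(a,c_0,\ldots,c_{n-1};b)\leftrightarrow\theta(c_0,\ldots,c_n;b)$.
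\end{proof}

In NIP theories we obtain a characterisation of invariant externally definable sets.

\begin{cor}[$T$ is NIP]
A set $X\subseteq\monster^{|y|}$ is externally definable and $M$-invariant if and only if $X=d_q\theta$ for some $\theta(z;y)\in L$ and some global type $q$ finitely satisfiable in $M$.
\end{cor}
\begin{proof}
Sets of the form $d_q\theta$ clearly have both properties. Conversely, suppose that $X=\phi(a;\monster)$ is $M$-invariant. The $\phi$-type of $a$ over $\monster$ is then $M$-invariant, so it does not divide, and hence does not fork, over $M$. It therefore extends to a global $M$-invariant type $p$. Apply Theorem \ref{th_main} to $X=d_p\phi$.
\end{proof}

\subsection{NIP formulas}

In Lemma \ref{lem_pair} we used that $p$ is NIP for formulas other than $\phi$. This cannot be avoided.

\begin{prop}\label{prop_local}
There are a structure $M$, a global $M$-invariant type $p(x)$ and an NIP formula $\phi(x;y)$ such that the conclusion of Corollary \ref{cor_finite} fails for $\Delta=\{\phi\}$. In particular, $d_p\phi$ is not of the form $d_q\theta$ with $q$ finitely satisfiable in $M$.
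\end{prop}
\begin{proof}
Let $M$ be the set of finite non-empty matrices with entries in $\{0,1\}$, with rows and columns numbered from $0$. Let $\tau_{i,j}$ be the permutation of $M$ which switches the $(i,j)$ entry of every matrix that has one. Let $G_k$ be the group generated by the $\tau_{i,j}$ with $j\geq k$. Let $L_k$ have a symbol for each $G_k$-invariant relation on $M$, and let $L$ be the increasing union of the $L_k$.

Let $\phi(x;y)\in L_0$ say that $x$ has at least as many rows as $y$, that $x$ has at most as many columns as $y$, and that they agree on their common entries. Consider $b_0,b_1,b_2\in M$, where $b_0$ has the most rows. Suppose that $a$ has $k$ columns and $\phi(a;b_0)$ holds. Then $\phi(a;b_i)$ holds if and only if $b_i$ has at least $k$ columns and its entries in the first $k$ columns agree with those of $b_0$. This condition depends only on $k$ and is monotone in $k$. So among such $a$, the patterns $(0,1)$ and $(1,0)$ cannot both occur on $(b_1,b_2)$. Hence no triple is shattered, and $\phi$ is NIP.

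Fix a non-principal ultrafilter on $\omega$, along which all limits are taken. Let $o_{t,k}$ be the zero matrix with $t$ rows and $k$ columns. It is fixed by $G_k$. Therefore, if $k'\geq k$ and $\psi(x;y)$ is an $L_{k'}$-formula, the set of $b\in M$ such that $\psi(o_{t,k};b)$ holds for almost all $t$ is $G_{k'}$-invariant, and so $\emptyset$-definable. Thus $\lim_t\tp(o_{t,k}/M)$ extends to a global $\emptyset$-definable type $p_k$. Its $\phi$-definition $P_k(y)$ says that $y$ has at least $k$ columns and that the first $k$ are zero. Let $p=\lim_kp_k$. This type is invariant, and $d_p\phi=\bigcap_kP_k(\monster)$.

Given $k$, take
\[b\models\lim_t\tp(o_{t+1,t+1}/M),\qquad b'\models\lim_t\tp(\tau_{t,k}(o_{t+1,t+1})/M).\]
The map $\tau_{t,k}$ preserves $L_k$, and it fixes any given element of $M$ once $t$ is large. So $b$ and $b'$ have the same $L_k$-type over $M$. However $b\in d_p\phi$, whereas $b'$ does not satisfy $P_{k+1}$. Since every finite set of formulas lies in some $L_k$, we are done.
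\end{proof}

\section{Definable types in dp-minimal theories}

We now prove Theorem \ref{th_counter}. In the binary tree equipped with its level preorder, there is no definable type at infinite level, because such a type would define a branch. That tree is not dp-minimal, since the level of a node and its branch can vary independently. We will code the nodes by pairs of points, in such a way that a single point carries no information about branches.

\subsection{The structure}

Let $M_0$ be the set of triples $(i,n,s)$ with $i\in\{0,1\}$, $n<\omega$ and $s\in\mathbb Z/2^n\mathbb Z$. We call $i$ the \emph{colour}, $n$ the \emph{level} and $s$ the \emph{value} of the point. An \emph{edge} of level $n$ is a pair $((0,n,s),(1,n,s'))$, and its \emph{difference} is $s-s'$. The language consists of:
\begin{itemize}
\item a predicate for the points of colour $0$;
\item the preorder $\leq$ which compares levels;
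\item a $4$-ary relation $R$, which holds of two edges of levels $n$ and $n'$ when their differences agree modulo $2^{\min(n,n')}$, and of nothing else.
\end{itemize}
Let $T$ be the theory of $M_0$.

\begin{prop}\label{prop_dpmin}
The theory $T$ is dp-minimal.
\end{prop}
\begin{proof}
The structure $M_0$ is interpretable in $\mathbb Q_2$. We may therefore take $\monster$ to be interpreted in a sufficiently saturated elementary extension $K$ of $\mathbb Q_2$, with valuation $v$ and valuation ring $\mathcal O$. The levels are then the non-negative elements $\lambda$ of the value group, and the values at level $\lambda$ range over $V_\lambda=\mathcal O/\{x:v(x)\geq\lambda\}$. We treat levels as imaginary elements of $\monster$.

The field $\mathbb Q_2$ is dp-minimal \cite{DGL}. The set of levels is a definable image of a subset of $K$, and so is the set of points of any given colour and level. Dp-rank does not increase under definable images or on passing to a reduct, so these sets have dp-rank at most $1$ in $T$.

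Let $I_0,I_1$ be mutually indiscernible over $A$, all consisting of real elements, and let $a$ be a point of level $\lambda$. We must show that some $I_l$ is indiscernible over $Aa$. Say that $I_l$ \emph{meets} $\lambda$ if some point of $AI_l$ has level $\lambda$.

\smallskip\noindent
\underline{Claim}: If $I_l$ does not meet $\lambda$ and is indiscernible over $A\lambda$, then it is indiscernible over $Aa$.

Proof: Adding a fixed element of $V_\lambda$ to the values of all points of level $\lambda$, of both colours, leaves all differences unchanged. This gives a group of automorphisms which fixes $AI_l$ and is transitive on the set $Y$ of points with the same colour and level as $a$. So for $\delta\in L(A)$ and $\bar b$ from $I_l$, the formula $\delta(a;\bar b)$ is equivalent to $(\forall x\in Y)\,\delta(x;\bar b)$. As $Y$ is $\lambda$-definable, the claim follows.

\smallskip
If neither sequence meets $\lambda$, then one of them is indiscernible over $A\lambda$, because the set of levels has dp-rank at most $1$. The claim applies to that sequence.

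If $I_l$ meets $\lambda$, then $\lambda$ is definable over $AI_l$, so $I_{1-l}$ is indiscernible over $AI_l\lambda$. If $I_{1-l}$ does not meet $\lambda$, the claim applies to it.

Finally, if both sequences meet $\lambda$, then by the previous observation they are mutually indiscernible over $A\lambda$. As $a$ lies in a $\lambda$-definable set of dp-rank at most $1$, one of them is indiscernible over $A\lambda a$.
\end{proof}

\subsection{A formula with no definable extension}

In a model of $T$, call a set of edges a \emph{branch} if it contains an edge of every level and any two of its members are $R$-related.

\begin{lemma}\label{lem_branch}
No model of $T$ has a definable branch.
\end{lemma}
\begin{proof}
For each formula, the assertion that none of its instances defines a branch is first order. So it is enough to consider $M_0$. Suppose that $Z$ is a branch defined with parameters of level at most $n$. Let $\tau$ add $2^n$ to the value of every point of colour $0$ and fix the points of colour $1$. It adds $2^n$ to all differences, so it is an automorphism. It fixes all points of level at most $n$, so $\tau(Z)=Z$. But an edge of level $n+1$ is not $R$-related to its image under $\tau$, a contradiction.
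\end{proof}

\begin{proof}[Proof of Theorem \ref{th_counter}]
Let $\phi(x_1,x_2;y)$ say that $(x_1,x_2)$ is an edge and $y\leq x_1$. Let $M\models T$, and let $d$ be any point whose level is above all levels of $M$. Any finitely many instances of $\phi$ have a common solution, so $\phi(x_1,x_2;d)$ does not divide over $M$. By Proposition \ref{prop_dpmin}, $T$ is NIP, so this formula does not fork over $M$.

Suppose that it belongs to an $M$-definable type $p$, and let $(a_1,a_2)\models p|_{Md}$. The set $Z$ of edges of $M$ which are $R$-related to $(a_1,a_2)$ is then definable in $M$. Any two members of $Z$ are $R$-related, since they are related to a common edge of higher level.

It remains to see that $Z$ contains an edge of each level $\lambda$ of $M$. This is not automatic, because $\lambda$ may be non-standard. We distinguish two cases.

If $Z$ contains an edge of every level of $M$, it is a definable branch, contradicting Lemma \ref{lem_branch}. This is always the case when $M=M_0$: each level of $M_0$ is finite, so all its edges lie in $M_0$, and one of them is related to $(a_1,a_2)$.

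For general $M$, we transfer from $M_0$. Let $\zeta(y_1,y_2;m)$, $m\in M$, be the $R$-definition of $p$, and suppose that $Z=\zeta(M;m)$ misses some level. The set $Z$ has the following three properties.
\begin{itemize}
\item[(i)] It contains the unique edge of level $0$.
\item[(ii)] If it contains an edge of some level, then it contains an edge of the next level.
\item[(iii)] It misses some level.
\end{itemize}
To verify (ii), let $(c_1,c_2)\in Z$ have level $\lambda$. In $M_0$, for every edge of level $n$ there are two edges of level $n+1$ such that every higher edge related to the first is related to one of these two. The same holds in $M$. So $M$ contains two edges of the level following $\lambda$, one of which is related to $(a_1,a_2)$ and hence lies in $Z$.

Properties (i)--(iii) are first order in $m$, so some instance of $\zeta$ has them in $M_0$. This is impossible by induction on $n<\omega$.
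\end{proof}

\begin{rem}\label{rem_quotient}
In Corollary \ref{cor_quotient}, one cannot ask that $\tp(a/\monster c)$ extend to an $Mc$-definable type over a larger monster model, even if $T$ is dp-minimal. Indeed, with the notation above, let $a$ realise a global $M$-invariant type containing $\phi(x_1,x_2;d)$, and let $\tp(c/\monster)$ be finitely satisfiable in $M$. Extend $Mc$ to a model $M'$ such that $\tp(M'/\monster)$ is still finitely satisfiable in $M$. The level of $d$ is then above all levels of $M'$, so no $M'$-definable global type contains $\phi(x_1,x_2;d)$.
\end{rem}

The type $q$ which we construct in Theorem \ref{th_main} depends on choices. For NIP theories, Simon \cite{SimInv} defines a canonical retraction $F_M$ from $M$-invariant types to types finitely satisfiable in $M$. We do not know whether it can serve the same purpose.

\begin{problem}
Let $T$ be NIP. In Theorem \ref{th_main}, can one take $q=F_M(p)^{(\omega)}$, if $\theta$ is allowed parameters from $M$?
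\end{problem}

\begin{thebibliography}{99}

\bibitem{AHHM} N. Alon, S. Hanneke, R. Holzman and S. Moran, \emph{A theory of PAC learnability of partial concept classes}, Proceedings of FOCS 2021.

\bibitem{BK} G. Boxall and C. Kestner, \emph{The definable $(p,q)$-theorem for distal theories}, J. Symb. Log. 83 (2018).

\bibitem{BKR} G. Boxall, C. Kestner and T. Rakotonarivo, \emph{Local definable $(p,q)$-theorem and a refinement}, preprint, arXiv:2610.21738.

\bibitem{CK} A. Chernikov and I. Kaplan, \emph{Forking and dividing in NTP$_2$ theories}, J. Symb. Log. 77 (2012).

\bibitem{CS} A. Chernikov and P. Simon, \emph{Externally definable sets and dependent pairs}, Israel J. Math. 194 (2013).

\bibitem{DGL} A. Dolich, J. Goodrick and D. Lippel, \emph{Dp-minimality: basic facts and examples}, Notre Dame J. Form. Log. 52 (2011).

\bibitem{EK} P. A. Estevan and I. Kaplan, \emph{Non-forking and preservation of NIP and dp-rank}, Ann. Pure Appl. Logic 172 (2021).

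\bibitem{FW} S. Floyd and M. Warmuth, \emph{Sample compression, learnability, and the Vapnik--Chervonenkis dimension}, Machine Learning 21 (1995).

\bibitem{HP} E. Hrushovski and A. Pillay, \emph{On NIP and invariant measures}, J. Eur. Math. Soc. 13 (2011).

\bibitem{Kap} I. Kaplan, \emph{A definable $(p,q)$-theorem for NIP theories}, Adv. Math. 436 (2024).

\bibitem{KR} A. Kruckman and N. Ramsey, \emph{A New Kim's Lemma}, Model Theory 3 (2024), arXiv:2309.02718.

\bibitem{Las} M. C. Laskowski, \emph{Forking and invariant types in monadic NIP theories}, preprint, arXiv:2609.25129.

\bibitem{SimDp} P. Simon, \emph{Dp-minimality: invariant types and dp-rank}, J. Symb. Log. 79 (2014), arXiv:1210.4479.

\bibitem{SimInv} P. Simon, \emph{Invariant types in NIP theories}, J. Math. Log. 15 (2015), arXiv:1401.6715.

\bibitem{Guide} P. Simon, \emph{A Guide to NIP Theories}, Lecture Notes in Logic 44, Cambridge University Press, 2015.

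\bibitem{SS} P. Simon and S. Starchenko, \emph{On forking and definability of types in some dp-minimal theories}, J. Symb. Log. 79 (2014).

\end{thebibliography}

\end{document}
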